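# Hard-edge and bulk universality for Muttalib–Borodin ensembles and log-gases by monotone comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove hard-edge and bulk universality for Muttalib–Borodin ensembles for every $\theta>0$ and every inverse temperature $\beta>0$. The regularity hypotheses are local: the potential need not be analytic or convex, and there is no one-cut condition. At the hard edge we construct a limit process for every $\theta$ and $\beta$, and prove its universality for potentials that are Lipschitz near the origin. In the bulk we prove fixed-label and fixed-energy convergence to $\mathrm{Sine}_\beta$ for log-gases with a locally $C^2$ mean-field perturbation, assuming only a macroscopic law of large numbers. Both theorems are also new for ordinary $\beta$-ensembles.

## 1. Introduction

### 1.1 The model and previous results

Fix $\theta>0$, $\beta>0$ and $\alpha>-1$. Let $V:[0,\infty)\to\mathbb R$ be continuous, with $V(x)/\log x\to\infty$ as $x\to\infty$. Put $\Delta(x,y)=|x-y|\,|x^\theta-y^\theta|$. The ensemble $\mathrm{MB}_n(V)$ has density proportional to
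$$
\prod_{i<j}\Delta(x_i,x_j)^{\beta/2}\prod_{i}x_i^{\alpha}e^{-\beta nV(x_i)/2},\qquad 0<x_1<\dots<x_n .
$$
For $\beta=2$ this is the Muttalib–Borodin ensemble. For $\theta=1$ it is a $\beta$-ensemble on the half-line. The empirical measure converges to an equilibrium measure $\mu_V$. We write $F_n$ and $F_V$ for their distribution functions.

**Hard edge.** For $\beta=2$ and $V(x)=x$, Borodin [Bo] showed that the points $n^{1+1/\theta}x_j$ converge to the determinantal process with kernel
$$
\mathbb K^{(\alpha,\theta)}(x,y)=\theta y^\alpha\int_0^1J_{\frac{\alpha+1}\theta,\frac1\theta}(ux)\,J_{\alpha+1,\theta}((uy)^\theta)\,u^\alpha du,\qquad J_{a,b}(z)=\sum_{j\ge0}\frac{(-z)^j}{j!\,\Gamma(a+jb)} .
$$
Universality was proved by Kuijlaars and Molag for $\theta=1/2$ [KM], by Molag for $1/\theta\in\mathbb N$ [Mo], by Wang and Zhang for $\theta\in\mathbb N$ [WZ], and by Wang for all $\theta>0$ [Wa]. These Riemann–Hilbert proofs need $\beta=2$ and a real analytic, one-cut regular $V$. Molag asks whether analyticity can be removed.

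For general $\beta$, the known results concern $\theta=1$. Ramírez and Rider [RR] identified the limit for linear $V$ as the spectrum of the stochastic Bessel operator. Rider and Waters [RW] proved universality for $\beta\ge1$ and polynomial $V$ with $V(x^2)$ uniformly convex.

**Bulk.** For $\theta\ne1$ and $\beta=2$, the sine limit is known for classical weights [Zh]. For general $V$ it is indicated without details in [Mo] when $1/\theta\in\mathbb N$, and stated as an expectation in [Wa].

For $\beta$-ensembles, bulk universality goes back to [BEY]. Fixed-label and fixed-energy universality are known for $\beta\ge1$ and one-cut regular $V\in C^4$ [EY, LSY]. Results for all $\beta>0$ or for several cuts require more smoothness or analyticity, together with global regularity of $\mu_V$ [Sh, BFG, Be]. The loop-equation method of [BH] covers rational $\beta$ and takes a local law as input. Additional smooth interactions are treated in [GV, Ve, FG] under convexity or smallness conditions. In the determinantal case $\theta=1$, $\beta=2$, Levin and Lubinsky [LL] need less smoothness than we do.

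### 1.2 Results

Put
$$
\gamma=\frac\theta{1+\theta},\qquad p=\frac1\gamma,\qquad \kappa=\min(1,\theta),\qquad A_0=\frac{(1+\theta)\sin\pi\gamma}{\pi\,\theta^{\gamma}} .
$$

**Theorem A (hard edge).** There is a random sequence $0<\Lambda_1<\Lambda_2<\dots\to\infty$, whose law depends only on $(\theta,\beta,\alpha)$, with the following property. Suppose that

- **(A1)** $|V(x)-V(y)|\le C|x^\kappa-y^\kappa|$ for $x,y$ near $0$;
- **(A2)** $F_V(x)\sim Ax^\gamma$ as $x\downarrow0$, for some $A\in(0,\infty)$.

Let $X_j=(An)^px_j$. Then for every $k$, $(X_1,\dots,X_k)$ converges to $(\Lambda_1,\dots,\Lambda_k)$ in total variation. The $k$-point correlation functions of $\{X_j\}$ converge in $L^1([0,R]^k)$ for every $R$.

For $\beta=2$, the process $\{A_0^{-p}\Lambda_j\}$ is determinantal with kernel $\mathbb K^{(\alpha,\theta)}$. For $\theta=1$, $\Lambda$ is a constant multiple of the stochastic Bessel spectrum.

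Condition (A1) holds whenever $V$ is Lipschitz near $0$. Condition (A2) is the integrated form of the usual condition for a hard edge at $0$.

The bulk theorem concerns a larger class of models. Normalise the stationary simple point process $\mathrm{Sine}_\beta$ of [VV] to have intensity one. For $\beta=2$ it is the sine-kernel process. Let $\Gamma=(\Gamma_j)_{j\in\mathbb Z}$ be its sequence of gaps under the Palm measure. This sequence is stationary, with $\mathbb E\Gamma_0=1$.

**Theorem B (bulk).** Let $x_1<\dots<x_n$ have density proportional to $\prod_{i<j}|x_i-x_j|^\beta e^{-\Psi_n(x)}$, where $\Psi_n:\mathbb R^n\to(-\infty,\infty]$ is symmetric. Let $J$ be an open interval, and suppose the following.

- **(B1)** There is a constant $K$ with this property. If any $n-m$ variables are frozen, then $\Psi_n$, as a function of the others on $J^m$, is either identically $+\infty$, or is $C^2$ with $|\partial_i\Psi_n|\le Kn$ and $\|\operatorname{Hess}\Psi_n\|_{\rm op}\le Kn$.
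- **(B2)** There is $F\in C^1(J)$ with $\rho=F'>0$ such that $\mathbb P(\sup_J|F_n-F|>\varepsilon)=O(n^{-D})$ for all $\varepsilon,D>0$.

Then for every $E\in J$:

**(a)** If $i_n/n\to F(E)$, then $\big(n\rho(E)(x_{i_n+j+1}-x_{i_n+j})\big)_j$ converges to $\Gamma$ in finite-dimensional distributions.

**(b)** The process $\sum_j\delta_{n\rho(E)(x_j-E)}$ converges in law to $\mathrm{Sine}_\beta$ in the vague topology.

**Corollary C.** Suppose that $V$ is $C^2$ near $E>0$ and that $\mu_V$ has a continuous positive density near $E$. Then (a) and (b) hold for $\mathrm{MB}_n(V)$, for all $\theta,\beta>0$. The same is true for $\beta$-ensembles on $\mathbb R$ with a continuous potential of superlogarithmic growth.

*Proof.* Take a small interval $J\ni E$. Condition (B2) is Lemma 2.1 below, or [AGZ, Theorem 2.6.1] on $\mathbb R$. For (B1), the pair term in $\Psi_n$ is $-\frac\beta2\log\frac{x^\theta-y^\theta}{x-y}$. It is smooth on $(0,\infty)^2$, and its first two $x$-derivatives are bounded on $J\times(0,\infty)$. ∎

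We do not treat the soft edge.

### 1.3 Method

Both proofs pass from macroscopic to microscopic information through an order relation. Nearby particles preserve the order automatically. Distant particles are controlled by the law of large numbers, and a small mismatch of densities among them outweighs any bounded change of potential.

At the hard edge we order positions, using an FKG-type inequality [KR]. In the bulk we order gaps along Dyson Brownian motion. Gap monotonicity of this dynamics was used in [Ts, AH]; the new step is to compare gases with different potentials and interactions (Proposition 4.6). Section 6 also uses the convexity created by frozen particles, as in [BEY], log-concavity of gaps (see also [LC]), and the two-sided Mermin–Wagner argument of [Pf].

Constants $c,C>0$ do not depend on $n$ and may change from line to line. A function of several variables is *increasing* if it is nondecreasing in each variable.

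## 2. Laws of large numbers

The first lemma is standard (see [Bu] for $\beta=2$). We recall the proof.

**Lemma 2.1.** $F_V$ is continuous. For each $\varepsilon>0$ there is $c>0$ such that $\mathbb P(\sup|F_n-F_V|>\varepsilon)\le e^{-cn^2}$ for large $n$.

*Proof.* The kernel $W(x,y)=V(x)+V(y)-\log\Delta(x,y)$ is lower semicontinuous and bounded below. It is infinite on the diagonal and tends to infinity at infinity. Thus $I(\mu)=\iint W\,d\mu\,d\mu$ has compact level sets. It is strictly convex where finite, because logarithmic energy is. Its unique minimiser is $\mu_V$, which has no atoms.

With respect to the product of the finite measures $x^\alpha e^{-\beta V/2}dx$, the unordered particles have density $Z_n^{-1}\exp(-\frac\beta4\sum_{i\ne j}W(x_i,x_j))$. Jensen's inequality gives $Z_n\ge\exp(-\frac\beta4n^2I(\mu')-O(n))$ for any $\mu'$ with bounded density and compact support in $(0,\infty)$. We can make $I(\mu')$ arbitrarily close to $I(\mu_V)$: restrict $\mu_V$ to a large compact subset of $(0,\infty)$, normalise, and average over dilations near the identity, using convexity.

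If $L_n$ is the empirical measure, then $\sum_{i\ne j}W\ge n^2\iint(W\wedge M)\,dL_ndL_n-Mn$. On a closed set of measures not containing $\mu_V$, the infimum of $\iint (W\wedge M)$ increases, as $M\to\infty$, to the infimum of $I$, which exceeds $I(\mu_V)$. So such a set has probability at most $e^{-cn^2}$. Finally, weak convergence to $\mu_V$ implies uniform convergence of distribution functions. ∎

For $V(x)=x$, the image of $\mu_V$ under $y=(x/\theta)^\theta$ is the Fuss–Catalan law [CR, FW]. For $0<\phi<\pi/(\theta+1)$, its density at
$$
y=\frac{\sin^{\theta+1}((\theta+1)\phi)}{\sin\phi\,\sin^\theta(\theta\phi)}\qquad\text{equals}\qquad\frac{\sin^2\phi\,\sin^{\theta-1}(\theta\phi)}{\pi\sin^\theta((\theta+1)\phi)} .
$$
Hence $\mu_V$ and its image under $x\mapsto x^\theta$ have compact support and Hölder distribution functions. Expanding at $\phi=\pi/(\theta+1)$ gives
$$
F_V(x)=A_0x^\gamma(1+O(x^\gamma)).\tag{2.1}
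$$

**Lemma 2.2.** For $V(x)=x$ there is $a>0$ such that $\mathbb P(\sup_{[0,1]}|F_n-F_V|>n^{-a})\le e^{-n}$ for large $n$.

*Proof.* Write $\mu=\mu_V$. By the Euler–Lagrange conditions [CR], the function $\zeta(x)=x-\int\log\Delta(x,t)\,d\mu(t)-\text{const}$ is nonnegative and vanishes on the support of $\mu$. Put
$$
\mathcal E=-\sum_{i\ne j}\log|x_i-x_j|+2n\sum_i\int\log|x_i-t|\,d\mu(t)-n^2\iint\log|s-t|\,d\mu(s)\,d\mu(t) .
$$
Let $\mathcal E'$ be the same expression after applying $x\mapsto x^\theta$ to the particles and to $\mu$. The density is proportional to $e^{-\beta(\mathcal E+\mathcal E')/4}\prod_i x_i^\alpha e^{-\beta n\zeta(x_i)/2}$. Under $\mu^{\otimes n}$, both $\mathcal E$ and $\mathcal E'$ have mean $O(n)$. By Jensen's inequality the normalising constant is at least $e^{-Cn}$.

In $\mathcal E$, replace $\log|s|$ by the larger function
$$
\log|s+i\epsilon|=\log\epsilon+\int_0^\infty e^{-\epsilon k}(1-\cos ks)\frac{dk}k .
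$$
This decreases the first and third terms. It increases the second by at most $Cn^2\epsilon^c$, by the Hölder property. Take $\epsilon$ to be a large negative power of $n$, and add the diagonal terms. We obtain
$$
\mathcal E\ge cn^2Q-Cn\log n,\qquad Q=\int_0^n|\widehat L_n(k)-\widehat\mu(k)|^2\frac{dk}k .
$$
Likewise $\mathcal E'\ge-Cn\log n$. Since $\int x^\alpha e^{-\beta n\zeta/2}dx\le C$, it follows that $\mathbb P(Q>n^{-1/2})\le e^{-n}$.

Let $f$ be the trapezoid equal to $1$ on $[0,x]$ and $0$ outside $[-1,x+h]$, with $x,h\le1$. Then $|\widehat f(k)|\le C/(h(1+k^2))$. By Cauchy–Schwarz, $|\int f\,d(L_n-\mu)|\le Ch^{-1}(Q^{1/2}+n^{-1})$. Take $h=n^{-1/8}$ and use the Hölder continuity of $F_V$. ∎

## 3. The hard edge

### 3.1 Two comparisons

The *$m$-point ensemble with weight $w$* has density proportional to $\prod_{i<j}\Delta(t_i,t_j)^{\beta/2}\prod_i t_i^\alpha w(t_i)$ on $0<t_1<\dots<t_m$.

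**Lemma 3.1.** Let $w_1,w_2$ be bounded weights, positive exactly on $(0,R_1)$ and $(0,R_2)$, with $R_1\le R_2<\infty$. Suppose $w_2/w_1$ is nondecreasing on $(0,R_1)$. Then $\mathbb E_{w_1}f\le\mathbb E_{w_2}f$ for every bounded increasing $f$.

*Proof.* By [KR, Theorem 2.2], it suffices that the two densities satisfy $q_1(s)q_2(t)\le q_1(s\wedge t)q_2(s\vee t)$ for all $s,t\in(0,\infty)^m$. We check this factor by factor. For the weights it is the hypothesis.

The ordering constraint and the interaction together are a product of positive powers of $(t_j-t_i)_+$ and $(t_j^\theta-t_i^\theta)_+$, over $i<j$. For these factors we need
$$
(b'-a)_+(b-a')_+\le(b-a)_+(b'-a')_+\qquad(a\le a',\ b\le b').
$$
If the left side is nonzero, the right side minus the left side is $(b'-b)(a'-a)\ge0$. ∎

Put $\nu=p\kappa-1=\min(\theta,1/\theta)>0$.

**Lemma 3.2.** Let $V$ and $\tilde V$ satisfy (A1), and let $A,\tilde A>0$. There is $c_0>0$ with the following property. Let $n\le\tilde n\le2n$, $0<\eta<1/10$ and $1\le m<L\le n$, with
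$$
(m/L)^\nu\le c_0\,\eta L/n.\tag{3.1}
$$
Let $X=(An)^px$ with $x\sim\mathrm{MB}_n(V)$, and $\tilde X=(\tilde A\tilde n)^p\tilde x$ with $\tilde x\sim\mathrm{MB}_{\tilde n}(\tilde V)$. Let $q$ be the sum of the probabilities that $X$ and $\tilde X$ violate
$$
|\log(X_j/j^p)|\le\eta\qquad(m\le j\le L).\tag{3.2}
$$
Then for every increasing $[0,1]$-valued function $f$ of the first $m$ coordinates,
$$
\mathbb Ef(X)\le\mathbb Ef(e^{3\eta}\tilde X)+q,\qquad \mathbb Ef(\tilde X)\le\mathbb Ef(e^{3\eta}X)+q .
$$

*Proof.* We prove the first inequality; the proof of the second is the same. For small $c_0$, (3.1) makes $m/L$ as small as we wish. In particular $8m\le L$.

Put $Y=e^{3\eta}\tilde X$. Condition on $(X_j)_{j>m}$ and $(Y_j)_{j>m}$, and suppose both ensembles satisfy (3.2) for $m<j\le L$. Then $Y_j\ge e^\eta X_j$ for those $j$. The first $m$ points of $X$ form the ensemble with weight
$$
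w_X(t)=\mathbf 1_{t<X_{m+1}}\,e^{-\beta nV(t/(An)^p)/2}\prod_{j>m}\Delta(t,X_j)^{\beta/2},
$$
and similarly for $Y$. For $t<X_{m+1}$, the argument of the potential lies in the region where (A1) holds. So for almost every such $t$,
$$
-\tfrac2\beta\,t\,(\log w_X)'(t)=\sum_{j>m}\chi(t/X_j)+O(n^{-\nu}t^\kappa),\qquad\chi(s)=\frac s{1-s}+\frac{\theta s^\theta}{1-s^\theta},
$$
and the same formula holds for $Y$.

The function $\chi$ is a sum of powers $s^b$, $b\ge\kappa$, with positive coefficients. Hence $\chi(e^\eta s)\ge e^{\kappa\eta}\chi(s)$. Also $\chi(s)\ge\kappa s^\kappa$, and $\chi(s)\le Cs^\kappa$ for $s\le1/2$. Therefore
$$
\sum_{m<j\le L}\big[\chi(t/X_j)-\chi(t/Y_j)\big]\ge\kappa\eta\sum_{m<j\le2m}\chi(t/Y_j)\ge c\eta\,m^{-\nu}t^\kappa .
$$
For $j>L$ we have $Y_j\ge L^p$ and $t/Y_j\le1/2$. Thus $\sum_{j>L}\chi(t/Y_j)\le CnL^{-1-\nu}t^\kappa$. Since $n^{-\nu}\le nL^{-1-\nu}$, we get
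$$
\tfrac2\beta\,t\,\big(\log(w_Y/w_X)\big)'(t)\ge t^\kappa\big(c\eta m^{-\nu}-CnL^{-1-\nu}\big)\ge0
$$
by (3.1), if $c_0$ is small.

By Lemma 3.1, every such conditional expectation of $f(X)$ is at most every such conditional expectation of $f(Y)$. The remaining conditionings cost at most $q$. ∎

### 3.2 Proof of Theorem A

**Step 1: the limit exists.** Let $X^{(n)}$ be the ensemble with $V(x)=x$, rescaled with $A=A_0$. With $a$ from Lemma 2.2 (we may assume $a<1$), choose $b>0$ such that $3b+4b/\nu<a$. Put
$$
\eta=n^{-b},\qquad L=\lfloor n^{1-2b}\rfloor,\qquad m=m(n)=\lfloor n^{1-2b-4b/\nu}\rfloor .
$$
Then (3.1) holds for large $n$. Let $n\le\tilde n\le2n$. By Lemma 2.2 and (2.1), with probability at least $1-e^{-n}$,
$$
X_j^{(\tilde n)}/j^p=1+O(n^{1-a}/m+L/n)=1+o(\eta)\qquad(m\le j\le L).
$$
So Lemma 3.2 applies with $q\le2e^{-n}$. Iterate it along $n,2n,4n,\dots$. For large $n$ and **all** $\tilde n\ge n$ we obtain
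$$
\mathbb Ef(X^{(n)})\le\mathbb Ef(e^{Cn^{-b}}X^{(\tilde n)})+Ce^{-n},\tag{3.3}
$$
and the same with $X^{(n)}$ and $X^{(\tilde n)}$ exchanged. Here $f$ is any increasing $[0,1]$-valued function of the first $m(n)$ coordinates.

Take for $f$ the indicator of the complement of a lower orthant. This shows that the laws of $(\log X^{(n)}_j)_{j\le k}$ are Cauchy in the Lévy metric on $\mathbb R^k$, so they converge. The limits are consistent in $k$ and define $0<\Lambda_1\le\Lambda_2\le\dots$.

Fix $R$, and apply (3.3) with $n=k$ large. For all $\tilde n\ge k$,
$$
\mathbb P(X_k^{(\tilde n)}\le R)\le\mathbb P(X_{m(k)}^{(\tilde n)}\le R)\le\mathbb P(X^{(k)}_{m(k)}\le2R)+Ce^{-k}\le C'e^{-k}.\tag{3.4}
$$
In particular $\Lambda_k\to\infty$ almost surely.

**Step 2: universality.** Let $V$ satisfy (A1) and (A2). Compare it with $\tilde V(x)=x$, taking $\tilde A=A_0$ and $\tilde n=n$. Fix $\eta$. By (A2) there is $\delta>0$ such that
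$$
0<F_V(x)\le2\delta\quad\Longrightarrow\quad\big|\log\big(A^px/F_V(x)^p\big)\big|\le\eta/2,
$$
and likewise for $\tilde V$. Put $L=\lfloor\delta n\rfloor$ and $m=\lfloor\delta'n\rfloor$, with $\delta'>0$ so small that (3.1) holds.

Since $F_n(x_j)=j/n$, Lemma 2.1 with $\varepsilon$ a small multiple of $\eta\delta'$ gives $q\le 2e^{-cn^2}$. In Lemma 3.2, let $n\to\infty$ and then $\eta\to0$. This shows that $(X_1,\dots,X_k)$ converges in law to $(\Lambda_1,\dots,\Lambda_k)$.

The same comparison, with $\eta=1/20$ and the coordinate $\min(k,m)$, turns (3.4) into
$$
\mathbb P(X_k\le R)\le C_Re^{-ck}\qquad(k\le n).\tag{3.5}
$$

**Step 3: total variation.** The density of $(X_1,\dots,X_k)$ has the form
$$
\prod_{i<j}\Delta(t_i,t_j)^{\beta/2}\prod_it_i^\alpha\,e^{-\beta n[V(t_i/(An)^p)-V(0)]/2}\;h_n(t).
$$
Here $h_n$ is the integral over the remaining particles, which lie above $t_k$. It is nonincreasing in the coordinatewise order. By (A1), the exponential factors tend to $1$ uniformly on bounded sets.

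The density integrates to at most one over $\{t_k<\epsilon\}$. By monotonicity, $h_n$ is therefore bounded on $\{t_1\ge\epsilon\}$, uniformly in $n$. Bounded families of monotone functions are precompact in $L^1_{\rm loc}$. Together with tightness on $(0,\infty)^k$, this makes the densities precompact in $L^1$. So the convergence holds in total variation, and the $\Lambda_j$ are distinct.

By (3.5), the process restricted to $[0,R]$ converges in total variation, and its number of points has uniformly bounded moments. Hence the correlation functions converge in $L^1([0,R]^k)$.

The two identifications of $\Lambda$ follow by taking $V(x)=x$ and using [Bo] and [RR]. ∎

## 4. A comparison principle for gaps

### 4.1 Gases and their dynamics

A *gas* is a sequence, indexed by $n$, of laws $\pi\propto e^{-H}$ on ordered configurations $(u_k)_{k\in\mathcal I}$. Here $\mathcal I$ is a set of $O(n)$ consecutive integers, and
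$$
H(u)=-\beta\sum_{i<j}\log(u_j-u_i)+\Phi(u).
$$
We require that $\Phi$ is symmetric and $C^2$ on $\mathbb R^{\mathcal I}$, that $\|\operatorname{Hess}\Phi\|_{\rm op}\le Kn$ for some constant $K$, and that $\prod_{i<j}(1+|u_i-u_j|)^\beta e^{-\Phi}$ is integrable. When two gases are compared we use the same $K$ for both.

By Cépa and Lépingle [CL], for every $\beta>0$ the equation
$$
du=-\nabla H(u)\,dt+\sqrt2\,dB\tag{4.1}
$$
has a unique strong, weakly ordered solution from any weakly ordered initial point. Moreover $\int_0^t(u_j-u_i)^{-1}ds<\infty$ for $i<j$. Let $P_t$ be its semigroup, and let $|\cdot|$ be the Euclidean norm.

**Lemma 4.1.**

1. Two solutions with the same noise satisfy $|u(t)-u'(t)|\le e^{Knt}|u(0)-u'(0)|$.
2. The law $\pi$ is reversible.
3. Let $t_0=1/(Kn)$. If the ball of radius $d$ about $w$ has $\pi$-measure at least $1/2$, then $(P_{t_0}f(w))^2\le2e^{2Knd^2}\pi(f^2)$ for bounded measurable $f$.
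4. If $\operatorname{Var}_\pi h\le C_P\,\pi(|\nabla h|^2)$ for all bounded $C^1$ functions $h$, then $\operatorname{Var}_\pi(P_tf)\le e^{-2t/C_P}$ for continuous $f$ with values in $[0,1]$.

*Proof.* For $s<\epsilon$, replace $-\beta\log s$ by its second-order Taylor polynomial at $\epsilon$. This gives a Hamiltonian $H_\epsilon\le H$ on $\mathbb R^{\mathcal I}$, with Lipschitz gradient and $\operatorname{Hess}H_\epsilon\ge-Kn$. Keep $n$ fixed. By dominated convergence, its Gibbs measure is $\pi_\epsilon=(1-\delta_\epsilon)\pi+\delta_\epsilon\pi'_\epsilon$, where $\pi'_\epsilon$ is a probability measure and $\delta_\epsilon\to0$.

If $u^\epsilon$ solves the regularised equation with the same noise, then
$$
\tfrac d{dt}|u-u^\epsilon|\le Kn|u-u^\epsilon|+|(\nabla H-\nabla H_\epsilon)(u)| .
$$
The last term is at most $C\sum_{i<j}(u_j-u_i)^{-1}\mathbf 1_{u_j-u_i<\epsilon}$, whose time integral tends to $0$. So $u^\epsilon\to u$ locally uniformly, almost surely.

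For the regularised diffusion, (1) and (2) are standard. F.-Y. Wang's Harnack inequality [FYW] states that
$$
(P^\epsilon_tf(w))^2\le P_t^\epsilon (f^2)(w')\,\exp\frac{Kn|w-w'|^2}{1-e^{-2Knt}} .
$$
Take $t=t_0$, integrate $w'$ over the ball against $\pi_\epsilon$, and let $\epsilon\to0$. This gives (3) for bounded continuous $f$, and hence for bounded measurable $f$.

For (4), any $h$ with values in $[0,1]$ satisfies
$$
\operatorname{Var}_{\pi_\epsilon}h\le\pi_\epsilon\big((h-\pi h)^2\big)\le C_P\,\pi_\epsilon(|\nabla h|^2)+\delta_\epsilon.
$$
Since $\frac d{dt}\operatorname{Var}_{\pi_\epsilon}(P_t^\epsilon f)=-2\pi_\epsilon(|\nabla P_t^\epsilon f|^2)$, we get $\operatorname{Var}_{\pi_\epsilon}(P^\epsilon_tf)\le\delta_\epsilon+e^{-2t/C_P}$. Let $\epsilon\to0$. ∎

A *profile* is a nondecreasing $C^1$ function $F$ on $\mathbb R$, with finite limits $a<b$ at $-\infty$ and $+\infty$, such that $F'=r\circ F$. Here $r$ is continuous, positive on $(a,b)$, and zero elsewhere. Thus $r$ is the particle density as a function of the label.

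When a gas is given a profile, we assume $\min\mathcal I/n\to a$ and $\max\mathcal I/n\to b$. A configuration is *$\varepsilon$-good* if $|F(u_k)-k/n|\le\varepsilon$ for all $k\in\mathcal I$.

**Lemma 4.2.** Fix $\varepsilon>0$. For large $n$, the stationary solution satisfies
$$
\mathbb P\big(u(t)\text{ is not $\varepsilon$-good for some }t\le n^2\big)\le n^5\big(\pi(\text{not $\varepsilon/2$-good})+e^{-n^2}\big).
$$

*Proof.* We use the Lyons–Zheng decomposition. By reversibility, the time reversal of $u$ on $[0,\tau]$ solves (4.1) with a Brownian motion $\widehat B$. Subtracting the two equations cancels the drift:
$$
\sqrt2\,(u(t)-u(0))=B(t)-\widehat B(\tau)+\widehat B(\tau-t).
$$
Take $\tau=n^{-3}$. Since $F$ is Lipschitz, the probability that some $F(u_k)$ moves by more than $\varepsilon/2$ during $[0,\tau]$ is at most $Cne^{-cn^3}$. Take a union bound over $n^5$ intervals. ∎

### 4.2 Reference gases

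Let $\lambda_1<\dots<\lambda_N$ be the Gaussian ensemble, with density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta e^{-\beta N\sum\lambda_i^2/4}$. Let $\rho_{sc}$ and $F_{sc}$ be the density and distribution function of the semicircle law on $[-2,2]$.

Suppose $N/n\to\ell\in(0,\infty)$. Let $T$ be smooth, with $T'>0$ and $T''$ compactly supported. A *reference gas* $v$ consists of the points $T(\lambda_j)$, relabelled by consecutive integers with $\min\mathcal I/n\to\tilde a$.

This is a gas. Indeed, with $S=T^{-1}$,
$$
\Phi(v)=-\beta\sum_{i<j}\log\int_0^1S'(v_i+t(v_j-v_i))\,dt+\sum_i\Big(\frac{\beta N}4S(v_i)^2-\log S'(v_i)\Big),
$$
which has Hessian $O(n)$. We give it the profile $\tilde F=\tilde a+\ell F_{sc}\circ S$. Then $\tilde b=\tilde a+\ell$, and
$$
\tilde r\big(\tilde a+\ell F_{sc}(\lambda)\big)=\ell\rho_{sc}(\lambda)/T'(\lambda).\tag{4.2}
$$
Let $\tilde F^{-1}:[\tilde a,\tilde b]\to[T(-2),T(2)]$ be the continuous inverse. Let $s_k$ be the point of $[\tilde a,\tilde b]$ nearest to $k/n$, and put $\bar v_k=\tilde F^{-1}(s_k)$.

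We use three standard facts about the law $\pi$ of $v$.

- $\pi(\text{not $\varepsilon$-good})\le e^{-c(\varepsilon)n^2}$, by [AGZ, Theorem 2.6.1].
- $|v-\bar v|^2/n\to0$ in probability, by Wigner's law with convergence of second moments.
- $\pi$ satisfies a Poincaré inequality with $C_P\le C/n$, by [BL] and because $T$ is Lipschitz.

**Lemma 4.3.** For each $\varepsilon>0$ there is $\varepsilon'>0$ such that the following holds for a reference gas, uniformly over initial points $w$ with $|w-\bar v|^2\le\varepsilon'n$. With probability $1-o(1)$, $v(t)$ is $\varepsilon$-good for all $t\le n^2$. Moreover, the law of $v(n^2)$ is within $o(1)$ of $\pi$ in total variation.

*Proof.* The ball of radius $d=2\sqrt{\varepsilon'n}$ about $w$ has $\pi$-measure $1-o(1)$. Let $v'$ be a stationary solution with the same noise. By Lemmas 4.1(1) and 4.2, with probability $1-o(1)$ we have, for all $t\le t_0$, that $|v(t)-v'(t)|\le ed$ and $v'(t)$ is $\varepsilon/2$-good.

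Suppose $\tilde F(v_k)>k/n+\varepsilon$ at such a time. Then the labels $j\in[k,k+\varepsilon n/4]$ exist, and $\tilde F(v_j)-\tilde F(v_j')\ge\varepsilon/4$ for all of them. So $|v-v'|^2\ge c\varepsilon^3n$, which is impossible for small $\varepsilon'$. The opposite deviation is excluded in the same way. This handles $t\le t_0$.

Let $f(w')$ be the probability, starting from $w'$, of failing to be $\varepsilon$-good at some time up to $n^2$. Lemma 4.2 gives $\pi(f^2)\le e^{-c(\varepsilon)n^2}$. By Lemma 4.1(3),
$$
(P_{t_0}f(w))^2\le2e^{8K\varepsilon'n^2-c(\varepsilon)n^2},
$$
which tends to $0$ for small $\varepsilon'$. This handles $t\ge t_0$.

Finally, let $f$ be any continuous function with values in $[0,1]$. Apply Lemma 4.1(3) to $P_{n^2-t_0}f-\pi f$, and then use Lemma 4.1(4). This gives $|P_{n^2}f(w)-\pi f|^2\le2e^{8K\varepsilon'n^2-cn^3}$. ∎

### 4.3 Preservation of the gap order

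Write $g_i(u)=u_{i+1}-u_i$. Define
$$
C_i(u)=\beta\sum_{k\ne i,i+1}\frac1{(u_{i+1}-u_k)(u_i-u_k)},\qquad G_i(u)=\frac{2\beta}{g_i(u)}-g_i(u)\,C_i(u).
$$
Each term of $C_i$ is positive and nonincreasing in every gap. For $\sigma>0$, let $C_i^\sigma$ be the part of the sum with $|k-i|>\sigma n$.

Under (4.1), the drift of $g_i$ is $G_i-(\partial_{i+1}-\partial_i)\Phi$. By symmetry, $(\partial_{i+1}-\partial_i)\Phi$ vanishes when $u_i=u_{i+1}$. The Hessian bound therefore gives
$$
|(\partial_{i+1}-\partial_i)\Phi(u)|\le Kn\,g_i(u).\tag{4.3}
$$

**Lemma 4.4.** Let $x$ and $y$ solve (4.1) for two gases. Suppose every label of $y$ is a label of $x$, and equal labels use the same Brownian motion. Suppose that for every gap $i$ of $y$ we have $g_i(x(0))\le g_i(y(0))$ and
$$
C_i^\sigma(x(t))\ge C_i^\sigma(y(t))+2Kn\qquad(t\le n^2).\tag{4.4}
$$
Then $g_i(x(t))\le g_i(y(t))$ for all these $i$ and all $t\le n^2$.

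*Proof.* Label $y$ by $1,\dots,m$. The noise cancels in $g_i(x)-g_i(y)$, so
$$
U(t)=\sum_{i=1}^{m-1}\big(g_i(x)-g_i(y)\big)_+
$$
is absolutely continuous, and $U(0)=0$. At almost every time all gaps are positive. Put $\mathcal A=\{i:g_i(x)>g_i(y)\}$. By (4.3),
$$
U'\le\sum_{i\in\mathcal A}\big[G_i(x)-G_i(y)+2Kn\,g_i(x)\big].
$$

Let $z$ be an $m$-point configuration with gaps $\max(g_i(x),g_i(y))$. Bound the terms of $C_i(z)$ with $|k-i|\le\sigma n$ by those of $x$, and the other terms by those of $y$. This gives
$$
C_i(x)-C_i(z)\ge C_i^\sigma(x)-C_i^\sigma(y)\ge2Kn .
$$
For $i\in\mathcal A$ we have $g_i(z)=g_i(x)$, so $G_i(x)+2Kn\,g_i(x)\le G_i(z)$.

For $i\notin\mathcal A$ we have $g_i(z)=g_i(y)$ and $C_i(z)\le C_i(y)$, so $G_i(z)\ge G_i(y)$. Hence
$$
U'\le\sum_{i\in\mathcal A}[G_i(z)-G_i(y)]\le\sum_{i=1}^{m-1}[G_i(z)-G_i(y)] .
$$
For an $m$-point configuration the sum telescopes:
$$
\sum_{i=1}^{m-1}G_i(u)=\sum_{k<m}\frac\beta{u_m-u_k}+\sum_{k>1}\frac\beta{u_k-u_1}.
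$$
This is decreasing in every gap. So $U'\le0$, and $U\equiv0$. ∎

Condition (4.4) involves only macroscopically separated particles, so it can be read off from the profiles.

**Lemma 4.5.** For each profile there is a function $\omega(\sigma)$, tending to $0$ as $\sigma\to0$, with the following property. For small fixed $\sigma$ and large $n$, every $\sigma^2$-good configuration satisfies, at every gap $i$,
$$
\Big|\frac\sigma nC_i^\sigma(u)-2\beta\,r(i/n)^2\Big|\le\omega(\sigma).
$$

*Proof.* Let $j\in\{i,i+1\}$ and $|k-i|>\sigma n$. Then $F(u_k)-F(u_j)=\frac{k-i}n(1+O(\sigma))$. By the mean value theorem,
$$
\frac1{u_k-u_j}=\frac{n\,r(s)}{k-i}(1+O(\sigma))\quad\text{for some $s$ with}\quad\Big|s-\frac in\Big|\le\frac{2|k-i|}n .
$$
The terms with $|k-i|>\sqrt\sigma\,n$ therefore contribute $O(\sqrt\sigma)$ to $\sigma C_i^\sigma/n$. In the other terms $r(s)=r(i/n)+o_\sigma(1)$, because $r$ is uniformly continuous. Also, as $n\to\infty$,
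$$
\sum_{\sigma n<|l|\le\sqrt\sigma n}\frac{\sigma n}{l^2}\to2(1-\sqrt\sigma).
$$
This proves the claim if all labels within $\sqrt\sigma\,n$ of $i$ exist. Otherwise $i/n$ is within $2\sqrt\sigma$ of $a$ or $b$. Then $r(i/n)=o_\sigma(1)$, and both quantities in the claim are $o_\sigma(1)$. ∎

**Proposition 4.6.** Let $u$ be a gas with profile $(F,r,a,b)$. Suppose that $\pi(\text{not $\varepsilon$-good})=o(n^{-5})$ for every $\varepsilon>0$. Let $v$ be a reference gas with profile $(\tilde F,\tilde r,\tilde a,\tilde b)$.

1. If $\tilde r<r$ on $[\tilde a,\tilde b]$, they can be coupled so that, with probability $1-o(1)$, $g_i(u)\le g_i(v)$ for every gap $i$ of $v$.
2. If $r<\tilde r$ on $[a,b]$, they can be coupled so that, with probability $1-o(1)$, $g_i(v)\le g_i(u)$ for every gap $i$ of $u$.

*Proof.* The hypothesis forces $[\tilde a,\tilde b]\subset(a,b)$ in case (1), and $[a,b]\subset(\tilde a,\tilde b)$ in case (2). So the labels are nested as Lemma 4.4 requires, with $x$ the denser gas. On the smaller interval the two squared densities differ by at least a positive constant. By Lemma 4.5 we can fix $\sigma$ so small that, for large $n$, (4.4) holds whenever both configurations are $\sigma^2$-good. Take $\varepsilon=\sigma^2$, and let $\varepsilon'$ be given by Lemma 4.3.

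Start $u$ from its equilibrium law, and define $v(0)$ from $u(0)$ as follows.

In case (1), put
$$
v_k(0)=u_k(0)+(\tilde F^{-1}-F^{-1})(s_k).
$$
The function $\tilde F^{-1}-F^{-1}$ has derivative $1/\tilde r-1/r>0$ on $(\tilde a,\tilde b)$. So the gaps of $v(0)$ are at least those of $u(0)$.

In case (2), put $v_k(0)=\tilde F^{-1}(F(u_k(0)))$ when $k$ is a label of $u$. For smaller labels put $v_k(0)=\tilde F^{-1}(s_k\wedge a)$, and for larger labels put $v_k(0)=\tilde F^{-1}(s_k\vee b)$. This configuration is ordered. The map $\tilde F^{-1}\circ F$ has derivative $(r/\tilde r)\circ F<1$. So on the labels of $u$, the gaps of $v(0)$ are at most those of $u(0)$.

In both cases $\max_k|v_k(0)-\bar v_k|\to0$ in probability. Run both dynamics with common Brownian motions, independent of $u(0)$. By Lemmas 4.2 and 4.3, with probability $1-o(1)$ both stay $\varepsilon$-good until time $n^2$. On that event Lemma 4.4 orders the gaps at time $n^2$. At that time $u$ has its equilibrium law, and the law of $v$ is within $o(1)$ of its equilibrium law in total variation. ∎

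## 5. Proof of Theorem B(a)

### 5.1 The Gaussian input

Valkó and Virág [VV] proved that $\sum_j\delta_{N\rho_{sc}(e)(\lambda_j-e)}$ converges in law to $\mathrm{Sine}_\beta$ for every $e\in(-2,2)$. This is our only microscopic input. Fix $k$, and put
$$
\Gamma^{N,j}=\big(N\rho_{sc}(0)\,g_{j+i}(\lambda)\big)_{|i|\le k}.
$$

**Lemma 5.1.** For every bounded continuous $f$ there are labels $j_N$ with $j_N/N\to1/2$ and $\liminf\mathbb Ef(\Gamma^{N,j_N})\ge\mathbb Ef(\Gamma)$.

*Proof.* We may assume $f\ge0$. Let $\phi\ge0$ be continuous, supported in $[-1,1]$, with integral one. By [VV], Fatou's lemma and the definition of the Palm measure,
$$
\liminf_N\mathbb E\sum_j\phi(N(\lambda_j-e))f(\Gamma^{N,j})\ge\rho_{sc}(e)\,\mathbb Ef\Big(\frac{\rho_{sc}(0)}{\rho_{sc}(e)}\Gamma\Big).
$$
Integrate over $|e|\le h$ and use Fatou's lemma again. The integral of $\phi(N(\lambda_j-e))$ is at most $N^{-1}\mathbf 1_{|\lambda_j|\le h+1/N}$. By Wigner's law we may replace this condition on $\lambda_j$ by $|j/N-\frac12|\le F_{sc}(h)-\frac12$, at a cost $o(1)$.

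So the average of $\mathbb Ef(\Gamma^{N,j})$ over these labels has lower limit at least $\mathbb Ef(\Gamma)-o_h(1)$. Choose the best label, and let $h\to0$ slowly. ∎

### 5.2 Localisation

Fix $\delta>0$ with $[E-2\delta,E+2\delta]\subset J$. Condition on the particles outside $I=(E-\delta,E+\delta)$, which we call the *exterior*.

By (B2) there are $\varepsilon_n\to0$ and $D_n\to\infty$ such that $\mathbb P(\sup_J|F_n-F|>\varepsilon_n)\le n^{-2D_n}$. Call an exterior *regular* if this event has conditional probability at most $n^{-D_n}$. By Markov's inequality, the exterior is regular with probability $1-o(1)$.

It therefore suffices to prove (a) and (b) along an arbitrary sequence of regular exteriors. **From now on all probabilities are conditional on such a sequence.**

Write the $m$ interior particles as $x_k=E+\delta\tanh u_k$. We have
$$
x_j-x_i=\frac{\delta\sinh(u_j-u_i)}{\cosh u_i\cosh u_j}.
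$$
So $u$ has a Hamiltonian of the form in Section 4, with
$$
\Phi=\Psi_n(x)-\beta\sum_{i<j}\log\frac{\sinh(u_j-u_i)}{u_j-u_i}+(\beta(m-1)+2)\sum_i\log\cosh u_i-\beta\sum_i\sum_{y\ \rm exterior}\log\Big|\frac{y-E}\delta-\tanh u_i\Big| .
$$
The first term has Hessian $O(n)$ by (B1). The functions $\log(\sinh s/s)$ and $\log\cosh s$ have bounded second derivatives. For $|c|\ge1$,
$$
\log|c-\tanh s|=\log\big(|c-1|e^s+|c+1|e^{-s}\big)-\log(2\cosh s),
$$
and both terms on the right have second derivative in $[0,1]$. So $\|\operatorname{Hess}\Phi\|_{\rm op}\le Cn$, however close the exterior particles are to $I$.

The integrability condition also holds. Indeed, for $s=u_j-u_i$ we have $(1+|s|)\sinh s/s\le C\cosh u_i\cosh u_j$, so the integrand is at most a constant times $\prod_i\cosh^{-2}u_i$.

Thus $u$ is a gas. Give it the profile $s\mapsto F(E+\delta\tanh s)$, with density function $r$ on $(a,b)\subset[0,1]$. By regularity of the exterior, it satisfies the hypothesis of Proposition 4.6. At $s_0=F(E)$ we have $r(s_0)=\delta\rho(E)$.

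### 5.3 The two bounds

Put $\Gamma^{(n)}=(n\,r(s_0)\,g_{i_n+i}(u))_{|i|\le k}$. Let $f$ be increasing and continuous on $[0,\infty]^{2k+1}$, and let $\eta>0$.

We use reference gases with $\tilde a=s_0-\ell/2$, labelled so that $T(\lambda_{j_N})$ receives the label $i_n$. Any sequence with $j_N/N\to1/2$ is allowed. Since $\lambda_{j_N+i}\to0$ in probability, (4.2) gives
$$
n\,r(s_0)\,g_{i_n+i}(v)=\frac{r(s_0)}{\tilde r(s_0)}\,\Gamma_i^{N,j_N}\,(1+o_{\mathbb P}(1)).
$$

*Upper bound.* Take $T$ linear, with $\tilde r(s_0)=r(s_0)/(1+\eta)$. Then $\tilde r$ is maximal at $s_0$, so $\tilde r<r$ on $[\tilde a,\tilde b]$ if $\ell$ is small. Choose $j_N$ by Lemma 5.1 for the function $-f((1+\eta)\,\cdot)$. Proposition 4.6(1) gives
$$
\limsup\mathbb Ef(\Gamma^{(n)})\le\mathbb Ef((1+\eta)\Gamma).
$$

*Lower bound.* Take $\ell=4$, so that $[a,b]\subset(\tilde a,\tilde b)$. By (4.2) we can choose a smooth $T'>0$ such that $\tilde r>r$ on $[a,b]$ and $\tilde r(s_0)=(1+\eta)r(s_0)$. Choose $j_N$ by Lemma 5.1 for $f(\cdot/(1+\eta))$. Proposition 4.6(2) gives
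$$
\liminf\mathbb Ef(\Gamma^{(n)})\ge\mathbb Ef(\Gamma/(1+\eta)).
$$

Let $\eta\to0$. These functions $f$ span a dense subspace of $C([0,\infty]^{2k+1})$, so $\Gamma^{(n)}$ converges in law to $(\Gamma_i)_{|i|\le k}$. Finally $u_{i_n+i}\to0$ in probability, so $g_{i_n+i}(x)=\delta\,g_{i_n+i}(u)(1+o_{\mathbb P}(1))$. This proves (a). ∎

## 6. Proof of Theorem B(b)

Keep the conditioning, and put $\xi_j=n\rho(E)(x_j-E)$ and $L=\sqrt{\log n}$. We show that particles fluctuate by $O(L)$, and that translations by a small multiple of $L$ barely change the local law. Part (b) then follows from (a) by averaging.

**Step 1: convexity and moments.** At least $\rho(E)\delta n/2$ exterior particles lie in $(E+\delta,E+2\delta)$ when $\delta$ is small. They add at least $cn/\delta$ to each diagonal entry of the Hessian in the $x$ variables. For small $\delta$ this outweighs $\operatorname{Hess}\Psi_n$. So we may assume that the Hessian $\mathcal H$ of the conditional Hamiltonian, in the $\xi$ variables, satisfies
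$$
\langle w,\mathcal Hw\rangle\ge\beta\sum_{i<j}\frac{(w_i-w_j)^2}{(\xi_i-\xi_j)^2}+\frac{|w|^2}n.\tag{6.1}
$$
The conditional law is thus log-concave. By Prékopa's theorem, so is the law of each gap $g_j=\xi_{j+1}-\xi_j$. By Borell's lemma, the $q$-th moment of a nonnegative log-concave variable is at most $C_q$ times the $q$-th power of its median.

Let $j_0$ be the first interior label with $\mathbb E\xi_j\ge0$. Then $j_0/n\to s_0$. We proved (a) for every sequence of labels with $i_n/n\to s_0$, so it holds uniformly over $|j-j_0|\le4n/\log n$. Uniformly in this range,
$$
\mathbb Eg_j^2\le C,\qquad\mathbb Eg_j\to1.\tag{6.2}
$$
In particular $\mathbb E\xi_j=(j-j_0)(1+o(1))+O(1)$.

**Step 2: variance.** The Brascamp–Lieb inequality [BL] states that
$$
\operatorname{Var}G\le\mathbb E\sup_{w\neq0}\frac{(\nabla G\cdot w)^2}{\langle w,\mathcal Hw\rangle}.\tag{6.3}
$$
Let $|j-j_0|\le n/\log n$, and choose $M$ with $2^M\le n/\log n<2^{M+1}$. For $0\le l\le M$, let $\bar w_l$ be the average of $w$ over the block $\mathcal B_l=\{j+2^l-1,\dots,j+2^{l+1}-2\}$. Then $\bar w_0=w_j$ and $\bar w_M^2\le2(\log n)|w|^2/n$. For $l<M$, put $D_l=\xi_{j+2^{l+2}}-\xi_j$. Then
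$$
(\bar w_l-\bar w_{l+1})^2\le4^{-l}D_l^2\sum_{i\in\mathcal B_l,\;k\in\mathcal B_{l+1}}\frac{(w_i-w_k)^2}{(\xi_i-\xi_k)^2}.
$$
By Cauchy–Schwarz and (6.1),
$$
w_j^2\le C\Big(\log n+\sum_{l<M}4^{-l}D_l^2\Big)\langle w,\mathcal Hw\rangle.
$$
By (6.2), $\mathbb ED_l^2\le C4^l$. Hence
$$
\operatorname{Var}\xi_j\le CL^2.\tag{6.4}
$$
Apply Chebyshev's inequality at the labels $j_0\pm2^l$. With probability $1-o(1)$,
$$
\#\{j:|\xi_j|\le R\}\le CR\qquad\text{for all }n^{1/4}\le R\le n^{3/4}.\tag{6.5}
$$

**Step 3: approximate translation invariance.** Take a smooth even function $\psi$ with values in $[0,1]$. Let it equal $1$ on $|s|\le n^{1/4}$ and $0$ on $|s|\ge n^{1/3}$, with $|\psi'(s)|\le C/(|s|\log n)$. For all $n$ particles, including the exterior, put
$$
Q_{ij}=\frac{\psi(\xi_i)-\psi(\xi_j)}{\xi_i-\xi_j},\qquad Q_{ii}=\psi'(\xi_i).
$$
Let shell $0$ be $\{|s|\le n^{1/4}\}$, and let shell $l\ge1$ be $\{2^{l-1}<|s|n^{-1/4}\le2^l\}$. For particles in shells $l\le l'$,
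$$
|Q_{ij}|\le\frac{C(1+l'-l)}{2^{l'}n^{1/4}\log n}.
$$
On the event (6.5), the $O(\log n)$ shells inside $|s|\le n^{3/4}$ contribute at most
$$
\frac C{(\log n)^2}\sum_{l\le l'}(1+l'-l)^22^{l-l'}\le \frac C{\log n}
$$
to $\sum Q_{ij}^2$. The other pairs contribute $O(n^{1/3}\cdot n\cdot n^{-3/2})$. So $\sum_{i,j}Q_{ij}^2\le C/L^2$ on this event.

For $|t|\le L$, the map $S_t:(\xi_j)\mapsto(\xi_j+t\psi(\xi_j))$ is a diffeomorphism of the interior configuration space. Let $q$ be the density of $\xi$. The density of $S_t^{-1}\xi$ is $q_t(\xi)=q(S_t\xi)\prod_j(1+t\psi'(\xi_j))$. By (B1),
$$
\frac{\sqrt{q_tq_{-t}}}q\ge\prod_{i<j}(1-t^2Q_{ij}^2)^{\beta/2}\prod_j(1-t^2Q_{jj}^2)^{1/2}\exp\Big(-\frac{Ct^2}n\sum_j\psi(\xi_j)^2\Big).
$$
All $tQ_{ij}$ are uniformly $o(1)$. So on the event (6.5), the right side is at least $e^{-Ct^2/L^2}$. Hence
$$
\int\sqrt{q_tq_{-t}}\ge1-Ct^2/L^2-o(1),\qquad\text{and so}\qquad\|q_t-q_{-t}\|_1\le C|t|/L+o(1).
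$$

Fix a continuous, compactly supported $\phi\ge0$, and put $f(\xi)=\exp(-\sum_j\phi(\xi_j))$. On $|s|\le n^{1/4}/2$, the configuration $S_{\pm t}^{-1}\xi$ coincides with $\xi\mp t$. Test $q_t$ and $q_{-t}$ against $f(\cdot-t)$, with $t=s/2$. For $0<\varepsilon<1$ this gives
$$
|\mathbb Ef(\xi-s)-\mathbb Ef(\xi)|\le C\varepsilon+o(1),\qquad\text{uniformly for }0\le s\le\varepsilon L.\tag{6.6}
$$

**Step 4: $\Gamma$ is ergodic.** Let $h$ be a smooth compactly supported function of finitely many consecutive gaps near $j_0$. Let $G$ be the sum of $\ell$ consecutive shifts of $h$. By (6.3) and the nearest-neighbour terms in (6.1),
$$
\operatorname{Var}G\le\beta^{-1}\,\mathbb E\sum_kg_k^2(\partial G/\partial g_k)^2\le C_h\ell .
$$
By (a), the same bound holds for $\Gamma$. So the ergodic averages of $h$ converge to a constant. Such functions are dense in $L^2$, so $\Gamma$ is ergodic.

Let $\Xi$ be the configuration with $\Xi_0=0$ and gaps $\Gamma$. Put $\bar f=\mathbb Ef(\mathrm{Sine}_\beta)$. The Palm inversion formula says that $\bar f=\mathbb E\int_0^{\Xi_1}f(\Xi-s)\,ds$, and $\mathbb E\Xi_1=1$. The $L^1$ ergodic theorem therefore gives
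$$
z_\ell:=\mathbb E\Big|\int_0^{\Xi_\ell}(f(\Xi-s)-\bar f)\,ds\Big|=o(\ell).
$$

**Step 5: averaging.** Fix $\ell$ and a large constant $R$. By (6.2) and (6.4), with probability at least $1-C/R^2$,
$$
[0,\varepsilon L]\subset[\xi_{j_0-\lceil RL\rceil},\,\xi_{j_0+\lceil RL\rceil}] .
$$
Cover this range of labels by $O(RL/\ell)$ deterministic consecutive blocks $[j,j+\ell]$. By (a) and (6.2), uniformly over these blocks,
$$
\mathbb E\Big|\int_{\xi_j}^{\xi_{j+\ell}}(f(\xi-s)-\bar f)\,ds\Big|\to z_\ell .
$$
At most two of the intervals $[\xi_j,\xi_{j+\ell}]$ overlap $[0,\varepsilon L]$ without being contained in it. By (6.2), the longest of all these intervals has expected length at most $C(\ell RL)^{1/2}$. Therefore
$$
\mathbb E\Big|\frac1{\varepsilon L}\int_0^{\varepsilon L}(f(\xi-s)-\bar f)\,ds\Big|\le\frac C{R^2}+\frac{CR}\varepsilon\cdot\frac{z_\ell+o(1)}\ell+\frac{C(\ell RL)^{1/2}}{\varepsilon L}.
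$$
Combine this with (6.6). Let $n\to\infty$, then $\ell\to\infty$, then $R\to\infty$, and finally $\varepsilon\to0$. We obtain $\mathbb Ef(\xi)\to\bar f$. Thus the Laplace functionals converge to those of $\mathrm{Sine}_\beta$, which proves (b). ∎
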